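# The Langlands correspondence for GL(n) with torsion coefficients over a global field of characteristic p > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be the function field of a curve over a finite field of characteristic $p$, and let $\ell\ne p$ be a prime. We prove that every continuous representation of the Galois group of $F$ with coefficients in a finite local ring of residue characteristic $\ell$ is automorphic. No assumption is made on the rank, on $\ell$, or on the residual representation. We deduce a theorem "$R=T$" for every semisimple residual representation, reducible or not, and de Jong's conjecture for every $\ell\neq p$, including $\ell=2$.

# Introduction

## Some history

### The trace formula and reciprocity

Over a function field, the spectral decomposition of automorphic forms is due to Morris (see [MW]). The trace formula is one of the main tools in the proof of the Langlands correspondence for $\mathrm{GL}(n)$, by Drinfeld for $n=2$ and by L. Lafforgue [La] in general. Labesse and Lemaire [LL] established the twisted trace formula for all reductive groups. Their aim is to recover in characteristic $p$ what is known about automorphic representations over number fields.

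### Deformation rings

Over number fields, one of the main uses of this theory, through base change, is in theorems of the form $R=T$. Such a theorem identifies a ring classifying Galois representations over Artinian rings with an algebra of Hecke operators. Identities between traces do not suffice to prove one. They are identities between complex numbers, and a representation modulo $\ell^k$ that does not lift to characteristic zero leaves no mark on them.

For function fields, de Jong [dJ] isolated the difficulty in a conjecture: a continuous representation of the arithmetic fundamental group over $\mathbb F_\ell((T))$, or over a finite extension of it, has finite image on the geometric fundamental group.

## The case of global fields of characteristic p > 0

### State of the question

De Jong proved his conjecture for $n\le2$. Böckle and Khare [BK] obtained further cases under hypotheses on the residual image. Gaitsgory [Ga] proved it for $\ell>2$ by the methods of the geometric Langlands programme. For odd $\ell$, this result, combined with [dJ] and [La], gives $R=T$ when the residual representation is absolutely irreducible on the geometric fundamental group.

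Automorphy lifting for other groups, with large residual image, is proved in [BHKT]. A conjectural framework with integral coefficients is proposed in [Zh], and recent work on the related finiteness problems can be found in [Lu].

To our knowledge two cases remained open. One is the prime $\ell=2$ for $n\geq3$. The other, for every $\ell$, is a general theorem $R=T$ for reducible residual representations, where the Hecke algebra contains Eisenstein families.

### Object of this paper and perspectives

Let $X$ be a smooth, projective, geometrically connected curve over $\mathbb F_q$, with function field $F$ and adèle ring $\mathbb A$. Let $S$ be a non-empty finite set of places and $U=X-S$. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing $\sqrt q$ and the group $\mu_p$ of $p$-th roots of unity.

Put $G=\mathrm{GL}(n)$, and let $\mathcal H$ be the tensor product over $v\in U$ of the spherical Hecke algebras of $G(F_v)$ with coefficients in $\mathcal O$. By the Satake isomorphism, a representation $\sigma:\pi_1(U)\to \mathrm{GL}_n(R)$ over an $\mathcal O$-algebra $R$ defines a homomorphism $\lambda_\sigma:\mathcal H\to R$. When $R$ is local, the slopes of $\sigma$ at a point of $S$ are by definition those of its residual representation.

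For an effective divisor $\mathfrak n$ supported on $S$, let $K_{\mathfrak n}$ be the principal congruence subgroup of level $\mathfrak n$. Let $\mathbb T_{\mathfrak n}$ be the image of $\mathcal H$ in the endomorphisms of the module of functions $G(F)\backslash G(\mathbb A)/K_{\mathfrak n}\to\mathcal O$.

**Theorem A.** *Let $n\ge1$ and $b\geq0$. There is a divisor $\mathfrak n$ supported on $S$, depending only on $U$, $n$ and $b$, with the following property. Let $R$ be a local $\mathcal O$-algebra of finite cardinality, and let $\sigma:\pi_1(U)\to\mathrm{GL}_n(R)$ be continuous with slopes at most $b$. Then there is a function*
$$\varphi:G(F)\backslash G(\mathbb A)/K_{\mathfrak n}\to R$$
*which takes an invertible value and satisfies $h\varphi=\lambda_\sigma(h)\varphi$ for all $h\in\mathcal H$.*

Let $k$ be the residue field of $\mathcal O$ and let $\bar\sigma:\pi_1(U)\to\mathrm{GL}_n(k)$ be semisimple. Write $R^\square$ for its universal framed deformation ring. Let $R^{\rm tr}\subset R^\square$ be the closed subalgebra generated by the coefficients of the characteristic polynomials. If $\bar\sigma$ is absolutely irreducible, $R^{\rm tr}$ is the usual universal deformation ring [Ca].

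**Theorem B.** *For $\mathfrak n$ large enough, $\bar\sigma$ defines a maximal ideal $\mathfrak m$ of $\mathbb T_{\mathfrak n}$, and the completion of $\mathbb T_{\mathfrak n}$ at $\mathfrak m$ is isomorphic to $R^{\rm tr}$. In particular $R^{\rm tr}$ is reduced and flat over $\mathcal O$.*

**Theorem C.** *De Jong's conjecture holds for every $\ell\ne p$. That is, let $Y$ be a normal geometrically connected variety over $\mathbb F_q$ and $k$ a finite field of characteristic $\ell$. Then every continuous representation $\pi_1(Y)\to\mathrm{GL}_n(k((T)))$ has finite image on $\pi_1(Y_{\overline{\mathbb F}_q})$.*

The proofs use Lafforgue's theorem, but neither [Ga] nor the Taylor–Wiles method. Theorems A and B assume $S\neq\emptyset$ and impose no condition on the tame ramification at $S$. We do not decide whether the universal pseudo-deformation ring, of which $R^{\rm tr}$ is a quotient, is itself reduced. We treat only $\mathrm{GL}(n)$, and the stabilisation planned in [LL] is not addressed.

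## Structure of the text

### Technical differences

We follow Piatetski-Shapiro's converse theorem, in the form given in [CPS] where the vector is fixed at finitely many places. Three of its steps fail with torsion coefficients.

First, there is no spectral decomposition over $R$. We therefore treat the functional equation as an identity between Hecke operators on $\mathrm{GL}(n-1)$, with coefficients in the non-reduced ring $R\otimes\mathbb T$. Reading $L$-functions as Hecke operators goes back to [FGKV]. Checking identities over a flat and reduced universal ring is the method used by Helm and Moss [HM] in the local case.

Second, this requires a true Galois representation over $\mathbb T$. We obtain one by forcing the twists to be simple supercuspidal at $S$. The constant in the functional equation is then controlled by Yasuda's product formula.

Third, local $L$-factors do not exist in families, so the entireness of the completed $L$-function has no direct meaning. This is the main difficulty. Although $\sigma$ is not known to lift to characteristic zero, we show that the relevant cohomological data form a point of a smooth scheme. Entireness can then be checked at the complex points of that scheme (Proposition 6.3).

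### The four parts

Part I collects local and cohomological tools. Part II constructs two Whittaker series and expresses them through cusp forms on $\mathrm{GL}(n-1)$. Part III shows that they are proportional, which gives Theorem A. Part IV proves Theorems B and C.

# Part I. Local and cohomological tools

## 1. Notation and results used

### 1.1. The field F

For a place $x$ we write $\mathfrak o_x$, $\varpi_x$, $k_x$, $q_x$, $I_x$ and $\mathrm{Fr}_x$ for the ring of integers, a uniformiser, the residue field, its cardinality, the inertia group and a geometric Frobenius element. We write $\Phi$ for the geometric Frobenius of $\mathbb F_q$. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$.

Fix a non-zero rational differential on $X$, of order $\nu_x$ at $x$. It defines a character $\psi=\prod\psi_x$ of $F\backslash\mathbb A$ with values in $\mu_p$. We also write $\psi$ for the standard generic character of the upper triangular unipotent group.

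For $n=1$, Theorem A is class field theory. In Parts I–III we assume $n\geq2$ and put $r=n-1$. We embed $H=\mathrm{GL}(r)$ in $G$ by $h\mapsto\mathrm{diag}(h,1)$, and write $N\subset G$ and $N_H\subset H$ for the upper triangular unipotent subgroups. Define $\deg h$ by $|\det h|=q^{-\deg h}$. All $L$-functions are written in the variable $t=q^{-s}$. Put
$$\alpha_1=1,\qquad \alpha_2=\begin{pmatrix}0&1\\1_r&0\end{pmatrix}.$$

### 1.2. Results in characteristic zero

**(L)** ([La], VI.9 and VII.5.) A cuspidal representation $\tau$ of $\mathrm{GL}_m(\mathbb A)$ with central character $\omega_\tau$ of finite order has an irreducible $\ell$-adic Galois representation $\rho_\tau$. It corresponds to $\tau$ at every place under the local Langlands correspondence.

**(RS)** ([JPSS], §§2, 3 and 9.) Let $\pi$ be an irreducible unramified principal series of $G(F_v)$ with parameter $\sigma_v$. Let $\tau$ be an irreducible generic representation of $H(F_v)$ with parameter $\rho_v$, and put $V=\sigma_v\otimes\rho_v$. For Whittaker functions $W$ of $(\pi,\psi)$ and $W'$ of $(\tau,\psi^{-1})$, put
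$$Z_i(t)=\int_{N_H(F_v)\backslash H(F_v)}W(\alpha_ih)\,W'(h)\,|\det h|^{-1/2}\,t^{\deg h}\,dh\qquad(i=1,2).$$
Then $Z_1/L(V,t)$ and $Z_2/L(V^\vee,1/qt)$ are Laurent polynomials, and
$$Z_2=\omega_\tau(-1)^r\,\gamma(V,t)\,Z_1 .$$
For normalised unramified data, both quotients equal $1$. Here $Z_2$ is the usual dual integral after the substitution $h\mapsto w\,{}^th^{-1}$, where $w$ is the long Weyl element.

**(SC)** ([GR], [KL], [BH].) Let $I^+\subset H(F_s)$ be the standard pro-$p$ Iwahori subgroup. Consider the character of $k_s^\times\times I^+$ which is trivial on the scalars $k_s^\times$ and is given on $I^+$ by
$$y\mapsto\psi_s\Bigl(\varpi_s^{-\nu_s-1}\bigl(y_{12}+\dots+y_{r-1,r}+\varpi_s^{-1}(y-1)_{r1}\bigr)\Bigr).$$
It occurs in no representation induced from a proper parabolic subgroup. The irreducible representations containing it are supercuspidal and are unramified twists of one another. Their parameters have Swan conductor $1$. The same holds for the inverse character.

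### 1.3. Results with torsion coefficients

Let $A$ be a finite local $\mathcal O$-algebra, and let $A'$ be its strict henselisation.

**(Gr)** ([D2], Theorem 2.2.) Grothendieck's formula $L(K,t)=\det(1-t\Phi\mid R\Gamma_c(K))^{-1}$ holds for constructible complexes $K$ of $A$-modules of finite Tor-dimension on a curve over $\mathbb F_q$.

**(Y)** ([Y1], [Y2], extending [D1] and [Lau].) A continuous representation $V$ of the Weil group of $F_x$ on a free $A'$-module has a local constant $\varepsilon_0(V)\in A'^\times$. It is compatible with local homomorphisms of coefficient rings. Put
$$a(V)=\mathrm{sw}(V)+(1+\nu_x)\,\mathrm{rk}\,V .$$
For unramified $W$ one has
$$\varepsilon_0(V\otimes W)=\varepsilon_0(V)^{\mathrm{rk}\,W}\,\det W(\mathrm{Fr}_x)^{a(V)} .$$
Let $\mathcal F$ be a lisse sheaf of free $A$-modules on an open set $U'$ on which all $\nu_x$ vanish. Then $\det(-\Phi\mid R\Gamma_c(\overline{U'},\mathcal F))^{-1}$ equals $\prod_{x\notin U'}\varepsilon_0(\mathcal F_x)$ times a power of $q$ that depends only on $X$ and $\mathrm{rk}\,\mathcal F$.

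## 2. Local complexes

Let $I_x'$ be the kernel of $I_x\to\mathbb Z_\ell(1)$, and let $\zeta$ be a generator of $I_x/I'_x$. Let $V$ be a continuous representation on a free module over a finite $\mathbb Z_\ell$-algebra. The submodule $V'=V^{I_x'}$ is a direct summand, and its formation commutes with base change.

The complex $R\Gamma(I_x,V)$ is represented by $\zeta-1:V'\to V'$, placed in degrees $0$ and $1$. Frobenius acts on the two terms by
$$\Phi_0=\mathrm{Fr}_x,\qquad\Phi_1=\mathrm{Fr}_x\,(1+\zeta+\dots+\zeta^{q_x-1}).$$
We put
$$D_x(V)=\det(1-t^{\deg x}\Phi_0),\qquad D_x'(V)=\det(1-t^{\deg x}\Phi_1).$$
These polynomials have the same degree and invertible leading coefficients. If $W$ is unramified, the complex of $W\otimes V$ is obtained by tensoring with the matrix $W(\mathrm{Fr}_x)$. It therefore makes sense for an arbitrary invertible matrix.

**Lemma 2.1.** *Let $V$ be a $\overline{\mathbb Q}_\ell$-representation. There is a monomial $\kappa(V,t)$ such that, for every unramified $W$ of rank $n$,*
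$$\gamma(W\otimes V,t)=\kappa(V,t)\,\det W(\mathrm{Fr}_x)^{a(V)}\,\frac{D_x(W\otimes V)}{D_x'(W\otimes V)} .$$

*Proof.* Write $H^i=H^i(I_x,W\otimes V)$ and $u=t^{\deg x}\mathrm{Fr}_x$. By local duality,
$$\gamma=\varepsilon\cdot\frac{\det(1-u\mid H^0)}{\det(1-u^{-1}\mid H^1)}=\varepsilon\cdot\det(-u\mid H^1)\cdot\frac{D_x}{D'_x}.$$
The factor $\varepsilon$ depends on $W$ only through the factor $\det W(\mathrm{Fr}_x)^{a(V)-\dim V^{I_x}}$. The factor $\det(-u\mid H^1)$ depends on $W$ only through $\det W(\mathrm{Fr}_x)^{\dim V^{I_x}}$. ∎

# Part II. Whittaker series and cusp forms on GL(n−1)

## 3. Two Whittaker series

### 3.1. Normalisation

By Riemann–Roch, there is a regular function on $U$ having at each $s\in S$ a pole of order $b_s>\max(b,1)$ prime to $p$. Let $\chi:\pi_1(U)\to\mu_p$ be its Artin–Schreier character.

Twisting $\sigma$ by $\chi$ corresponds to multiplying $\varphi$ by $\chi\circ\det$. So we may and do assume that *all slopes of $\sigma$ at $s$ equal $b_s$*. The representation $\sigma_0=\chi^{\oplus n}$, defined over $\mathcal O$, has the same property and will serve as a reference.

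### 3.2. Local functions

Let $s\in S$. Conjugate the group and the character of (SC) by a diagonal matrix $d$ with $d_i/d_{i+1}=\varpi_s^{-\nu_s-1}$. This gives a group $J_s$ and a character $\theta_s$ which agrees with $\psi$ on $N_H(F_s)\cap J_s$.

Let $f_{1,s}$ be the function on $H(F_s)$ supported on $N_H(F_s)J_s$ with $f_{1,s}(uj)=\psi(u)\theta_s(j)$. Put
$$f_{2,s}(h)=f_{1,s}(\varpi_s^{-e_s}h),\qquad e_s=n(b_s+1+\nu_s),$$
and $f_i=\prod_{s\in S}f_{i,s}$.

For $v\in U$, let $W_v$ be the spherical Whittaker function attached to the matrix $\sigma(\mathrm{Fr}_v)$ by Shintani's formula [Sh]. When $\nu_v\ne0$ we translate it on the left by a suitable diagonal matrix. Its values are universal polynomials over $\mathcal O$ in the entries of $\sigma(\mathrm{Fr}_v)^{\pm1}$. It is a Hecke eigenfunction with eigenvalues $\lambda_\sigma$, and it takes the value $1$. Put $W=\prod_{v\in U}W_v$. This is a function on $G(\mathbb A^S)$, where $\mathbb A^S$ denotes the adèles away from $S$.

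### 3.3. The series

For $g\in G(\mathbb A^S)$ and $i=1,2$ put
$$\Theta_i(g)=\sum_{\gamma\in N_H(F)\backslash H(F)}f_i(\gamma)\,W(\alpha_i\gamma g).$$
These sums are finite (see 4.3).

Let $P_1$ be the group of matrices with last row $(0,\dots,0,1)$, and let $P_2={}^tP_1$. Put $N_i=\alpha_i^{-1}N\alpha_i$. Then $P_i=N_iH$ and $N_i\cap H=N_H$. Extend $f_i$ to $P_i(F_S)$ by $f_i(uh)=\psi(\alpha_iu\alpha_i^{-1})f_i(h)$ for $u\in N_i(F_S)$. Then $\Theta_i$ is the sum of the same expression over $N_i(F)\backslash P_i(F)$.

The extended function $f_i$ is smooth and compactly supported modulo $N_i(F_S)$. It is therefore right invariant under a congruence subgroup. Hence there is a divisor $\mathfrak n_0$ with support $S$, independent of $\ell$, $R$ and $\sigma$, such that:

(3.1) $\Theta_i$ is left invariant under the elements of $P_i(F)$ that are congruent to $1$ modulo $\mathfrak n_0$.

The heart of the paper is the following statement, proved in §7.

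**Proposition 3.1.** *There are a faithfully flat $R$-algebra $R'$ and a unit $c\in R'$ such that $\Theta_1(g)=c\,\Theta_2(g)$ for all $g\in G(\mathbb A^S)$.*

## 4. A module of cusp forms

Fix $g\in G(\mathbb A^S)$. Let $\Sigma\subset U$ be a finite set containing the places where $g_v\notin G(\mathfrak o_v)$ or $\nu_v\neq0$, and put $U'=U-\Sigma$. For $v\in\Sigma$ put $J_v=H(F_v)\cap g_vG(\mathfrak o_v)g_v^{-1}$, and for $v\in U'$ put $J_v=H(\mathfrak o_v)$. Let $\theta$ be the character $\prod_{s\in S}\theta_s$ of $J=\prod_xJ_x$. Fix an idèle $z$ of degree one, viewed in the centre of $H(\mathbb A)$.

### 4.1. The module M

Let $M$ be the module of $\mathcal O$-valued functions on $H(F)z^{\mathbb Z}\backslash H(\mathbb A)$ that transform on the right under $J$ by $\theta$.

By (SC), all complex functions of this kind are cuspidal. They therefore form a finite-dimensional space ([LL], Theorem 7.1.1). So only finitely many double cosets can support such a function, and $M$ is free of finite rank. On any other double coset the function is killed by $\xi-1$ for some $\xi\in\mu_p$ with $\xi\neq1$, and this element is a unit. Hence the functions of the same kind with values in any $\mathcal O$-algebra $B$ form the module $M\otimes B$.

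Integration identifies the dual of $M\otimes\mathbb C$ with the space $M^*$ defined in the same way with $\theta^{-1}$. The space $M^*$ is the direct sum of its intersections with finitely many cuspidal representations $\tau$.

We let the spherical Hecke operators of $H$ at the places of $U'$ act on $M$ by the transposes of their actions on $M^*$. They generate a reduced, finite, flat $\mathcal O$-algebra $\mathbb T$, whose complex points are these $\tau$. We treat the local factors of $\mathbb T$ one at a time, and keep the notation $\mathbb T$ and $M$ for one factor and the corresponding summand.

### 4.2. The Galois representation

By (SC), there is for each $s\in S$ a representation $\rho_{0,s}$ with finite image such that the restriction to $s$ of every $\rho_\tau$ is an unramified twist of $\rho_{0,s}$. It does not depend on $g$ or $\Sigma$. For Proposition 3.1 we may enlarge $\mathcal O$ by a finite extension that is independent of $g$, and so we assume that $\rho_{0,s}$ is defined over $\mathcal O$.

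**Lemma 4.1.** *There is a continuous representation $\rho:\pi_1(U')\to\mathrm{GL}_r(\mathbb T)$ which specialises to $\rho_\tau$ at every $\tau$. Its restriction to $s\in S$ is isomorphic to $\rho_{0,s}\otimes\eta_s$, where $\eta_s$ is an unramified character with values in $\mathbb T^\times$.*

*Proof.* All slopes of $\rho_{0,s}$ equal $1/r$, and the same is true of its reduction modulo $\ell$. Every constituent of this reduction, restricted to $I_s$, has an integral Swan conductor. So the reduction is absolutely irreducible on $I_s$. In particular every $\rho_\tau$ is residually absolutely irreducible.

By (L) and Chebotarev's theorem, the traces of $\prod_\tau\rho_\tau$ lie in $\mathbb T$. Carayol's descent theorem ([Ca], Theorem 2) then gives $\rho$.

The representations $\rho$ and $\rho_{0,s}\otimes\mathbb T$ have the same trace on $I_s$, because $\mathbb T$ is reduced and flat. They are therefore isomorphic on $I_s$ ([Ca], Theorem 1). We take $\eta_s=\mathrm{Hom}_{I_s}(\rho_{0,s},\rho)$. ∎

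### 4.3. Poincaré series

Define functions on $H(\mathbb A)$ by
$$\xi_i(h)=f_i(h_S)\prod_{v\in U}W_v(\alpha_ih_vg_v)\,|\det h_v|^{-1/2}.$$
A smooth Whittaker function can be non-zero on a diagonal element $(a_j)$ only if the ratios $|a_j/a_{j+1}|$ are bounded. For almost all $v$ the bound is $1$. It follows that the part of $\xi_i$ of degree $d$ is compactly supported modulo $N_H(\mathbb A)$. It vanishes for $d\ll0$ if $i=1$, and for $d\gg0$ if $i=2$.

Sum this part over $N_H(F)\backslash H(F)$ and over $z^{\mathbb Z}$, multiply by $t^d$, and sum over $d$. This gives series
$$p_1\in(M\otimes R)((t)),\qquad p_2\in(M\otimes R)((t^{-1})).$$
By the product formula for absolute values:

(4.1) Before projection to a local factor of $\mathbb T$, the coefficient of $t^0$ in $p_i$, evaluated at $h=1$, is $\Theta_i(g)$ times a power of $\sqrt q$ that does not depend on $g$.

We now make the matrices at $\Sigma$ variable. Let $B$ be the coordinate ring of $\prod_{v\in\Sigma}\mathrm{GL}_n$ over $\mathcal O$, with universal matrices $\sigma_v$. Modify $\xi_i$ in two ways.

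* At $v\in\Sigma$, use the Whittaker function of the universal matrix $\sigma_v$.
* At $v\in U'$, use the function supported on $N_H(F_v)H(\mathfrak o_v)$ that sends $uy$ to $\psi(u)$.

The same construction then gives
$$m_1\in(M\otimes B)((t)),\qquad m_2\in(M\otimes B)((t^{-1})).$$
We write $m_i(\sigma)$ for their specialisations under $\sigma_v\mapsto\sigma(\mathrm{Fr}_v)$.

Put $A=\mathbb T\otimes R$ and $\mathcal F=\sigma\otimes\rho$. This is a lisse sheaf of free $A$-modules on $U'$. Put
$$L_1(\sigma)=L(U',\mathcal F,t),\qquad L_2(\sigma)=L(U',\mathcal F^\vee,1/qt).$$

**Lemma 4.2.** *We have $p_i=L_i(\sigma)\,m_i(\sigma)$ for $i=1,2$.*

*Proof.* Each coefficient of this identity involves the matrices $\sigma(\mathrm{Fr}_v)$ at finitely many places only, and is polynomial over $\mathcal O$ in their entries and inverse determinants. It is therefore enough to treat a Zariski dense set of complex matrices. Pair both sides with a decomposable vector of $\tau\cap M^*$ and unfold. The identity becomes the unramified computation in (RS). ∎

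# Part III. The functional equation

## 5. The cohomological side

Take the direct sum of the complexes of §2 for $\sigma_v\otimes\rho$, over all geometric points above $\Sigma$. We obtain a complex
$$C=\bigl[\,\partial:C^0\to C^1\,\bigr]$$
of free $\mathbb T\otimes B$-modules. We still write $\Phi_0,\Phi_1$ for the action of $\Phi$ on its two terms. Define elements of $(\mathbb T\otimes B)[t]$ and of $B$ by
$$D=\det(1-t\Phi_0),\qquad D'=\det(1-t\Phi_1),\qquad\Delta=\prod_{v\in\Sigma}(\det\sigma_v)^{a(\rho_v)} .$$
The integer $a(\rho_v)$ is the same at all complex points of $\mathbb T$, because Swan conductors can be read on the residual representation.

The quotient $\mu=\det\Phi_1/\det\Phi_0$ lies in $\mathbb T^\times$ and does not involve the $\sigma_v$. We write $D(\sigma)$, $\Delta(\sigma_0)$, and so on, for specialisations.

**Lemma 5.1.**

(i) *The complexes $R\Gamma_c(\overline{U'},\mathcal F)$ and $R\Gamma(\overline{U'},\mathcal F)$ are concentrated in degree $1$. Their cohomology groups $E$ and $E^*$ are free $A$-modules of the same rank $e$, which is independent of $\sigma$.*

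(ii) *We have $L_1(\sigma)=\det(1-t\Phi\mid E)$, and $L_2(\sigma)$ is a polynomial in $t^{-1}$.*

(iii) *With $\delta(\sigma)=\det(-\Phi\mid E)$, we have*
$$\mu\,\delta(\sigma)\,t^e\,D(\sigma)\,L_2(\sigma)=D'(\sigma)\,L_1(\sigma).\tag{5.1}$$

*The same statements hold for $\sigma_0$, with coefficients in $\mathbb T$.*

*Proof.* At $s\in S$ all slopes of $\mathcal F$ equal $b_s$, so wild inertia has no invariants and no coinvariants. Since $U'$ is affine, the two perfect complexes are concentrated in degree $1$ over each residue field of $A$. Hence $E$ and $E^*$ are projective. The Grothendieck–Ogg–Shafarevich formula shows that their common rank is constant and independent of $\sigma$. This proves (i).

Applying (Gr) to $\mathcal F$ and $\mathcal F^\vee$, and using duality, we get
$$L_1(\sigma)=\det(1-t\Phi\mid E),\qquad L_2(\sigma)=\det(1-t^{-1}\Phi^{-1}\mid E^*).$$
This proves (ii).

Now apply (Gr) to the derived direct image of $\mathcal F$ on $X$. Its stalks at $S$ vanish, so
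$$\det(1-t\Phi\mid E^*)\,D(\sigma)=L_1(\sigma)\,D'(\sigma).$$
Comparing leading coefficients gives $\det(-\Phi\mid E^*)=\mu\,\delta(\sigma)$, and (5.1) follows.

For $\sigma_0$, pass to the limit over the rings $\mathbb T/\ell^j$. ∎

Let $R'$ be the strict henselisation of $R$.

**Lemma 5.2.** *There is a unit $c_1\in R'$, independent of $g$, of $\Sigma$ and of the local factor $\mathbb T$, such that in $\mathbb T\otimes R'$*
$$\delta(\sigma)\,\Delta(\sigma)^{-1}=c_1\,\delta(\sigma_0)\,\Delta(\sigma_0)^{-1}.$$

*Proof.* Apply (Y) to $\sigma\otimes\rho$ and to $\sigma_0\otimes\rho$, over each local factor of $\mathbb T\otimes R'$.

At $v\in\Sigma$, the first local constant is $\varepsilon_0(\rho_v)^n\det\sigma(\mathrm{Fr}_v)^{a(\rho_v)}$. At $s\in S$, we have $a(\sigma_s\otimes\rho_{0,s})=re_s$. By Lemma 4.1 the first local constant at $s$ is therefore
$$\varepsilon_0(\sigma_s\otimes\rho_{0,s})\,\eta_s(\mathrm{Fr}_s)^{re_s}.$$
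The same formulas hold for $\sigma_0$. Dividing one product formula by the other gives the assertion, with
$$c_1=\prod_{s\in S}\frac{\varepsilon_0(\sigma_s\otimes\rho_{0,s})}{\varepsilon_0(\sigma_{0,s}\otimes\rho_{0,s})} .\qquad ∎$$

## 6. The automorphic side

A complex point $(\tau,(\sigma_v))$ of $\mathrm{Spec}(\mathbb T\otimes B)$ will be called *good* if each $\sigma_v$ is regular semisimple and defines an irreducible principal series. The good points form a dense open subset of the complex fibre.

For each $\tau$ put $\gamma_S=\prod_{s\in S}\gamma((\sigma_0\otimes\rho_\tau)_s,t)$. These representations are totally wild, so $\gamma_S$ is a product of $\varepsilon$-factors. By Lemma 4.1 and the formula for unramified twists,
$$\gamma_S=c_0\prod_{s\in S}\bigl(\omega_\tau(\varpi_s)\,t^{\,r\deg s}\bigr)^{e_s},\tag{6.1}$$
where $c_0$ does not depend on $\tau$, $g$ or $\Sigma$. Up to roots of unity and powers of $\sqrt q$, the constant $c_0$ is a product of local constants of representations with finite image. It is therefore an $\ell$-adic unit [D1]. We enlarge $\mathcal O$ so that it contains $c_0$.

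**Lemma 6.1.** *At a good point, let $\phi\in\tau\cap M^*$. Then*
$$\det(1-t\Phi_0\mid\ker\partial)\,\langle m_1,\phi\rangle\qquad\text{and}\qquad D'\,\langle m_2,\phi\rangle$$
*are Laurent polynomials. Moreover, as rational functions,*
$$c_0\,\langle m_2,\phi\rangle=\gamma_S\prod_{v\in\Sigma}\gamma(\sigma_v\otimes\rho_{\tau,v},t)\;\langle m_1,\phi\rangle .$$

*Proof.* We may assume that $\phi$ is decomposable. After unfolding, $\langle m_i,\phi\rangle$ is the product of the integrals $Z_i$ of (RS) over $v\in\Sigma$ and of an integral over $S$.

For $i=1$ the integral over $S$ is a constant. For $i=2$ it is the same constant multiplied by $c_0^{-1}\gamma_S$, by (6.1) and the definition of $f_2$.

The polynomial $\det(1-t\Phi_0\mid\ker\partial)$ is the inverse of the product of the local $L$-factors at $\Sigma$. Up to a monomial, the inverse of the product of the dual $L$-factors divides $D'$.

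Finally $\prod_{v\in\Sigma}\omega_{\tau_v}(-1)=1$, because $\omega_\tau$ is trivial on $F^\times$, on $k_s^\times$ for $s\in S$, and on $\mathfrak o_v^\times$ for $v\in U'$. The lemma now follows from (RS). ∎

**Proposition 6.2.** *The series $Dm_1$ and $D'm_2$ are Laurent polynomials with coefficients in $M\otimes B$, and*
$$c_0\,\Delta(\sigma_0)\,D'm_2=\mu\,\delta(\sigma_0)\,t^e\,\Delta\;Dm_1 .\tag{6.2}$$

*Proof.* Fix $\tau$ and put $\kappa=\prod_{v\in\Sigma}\kappa(\rho_{\tau,v},t)$. Take the $n$-th power of the functional equation of $\tau\otimes\chi$ [GJ], and rewrite it using (L) and Lemma 2.1. It reads
$$L_1(\sigma_0)=\gamma_S\,\kappa\,\Delta(\sigma_0)\,\frac{D(\sigma_0)}{D'(\sigma_0)}\,L_2(\sigma_0).$$
Comparing with (5.1) for $\sigma_0$, we find that at the point $\tau$
$$\gamma_S\,\kappa\,\Delta(\sigma_0)=\mu\,\delta(\sigma_0)\,t^e .$$

Lemmas 6.1 and 2.1 now give (6.2) at every good point, as an equality of Laurent polynomials. So the coefficients of the two sides agree at every good point.

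The module $M\otimes B$ is torsion-free, and an element of it that vanishes at all good points is zero. Hence (6.2) holds coefficient by coefficient. Its left side is a series in $t^{-1}$ and its right side is a series in $t$, so both are Laurent polynomials. ∎

The next proposition replaces the entireness of the completed $L$-function.

**Proposition 6.3.** *The series $L_1(\sigma)\,m_1(\sigma)$ is a Laurent polynomial.*

*Proof.* **A universal scheme.** Let $E_0$ be a free module of rank $e$. Let $\mathcal Y$ be the scheme over $\mathrm{Spec}(\mathbb T\otimes B)$ that classifies triples of linear maps
$$\beta:C^0\to E_0,\qquad\Psi:E_0\to E_0,\qquad\vartheta:C^1\to E_0$$
satisfying two conditions:

(a) the map $(\partial,\beta):C^0\to C^1\oplus E_0$ is injective on every fibre;

(b) $\Psi\beta-\vartheta\partial=\beta\Phi_0$.

Condition (a) defines an open subset of the affine space of all $\beta$. Over this subset $(\partial,\beta)$ is locally a split injection, so the linear map $(\Psi,\vartheta)\mapsto\Psi\beta-\vartheta\partial$ is surjective onto $\mathrm{Hom}(C^0,E_0)$. Hence (b) defines a torsor under a vector bundle, and $\mathcal Y$ is smooth over $\mathbb T\otimes B$.

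**Polynomiality on $\mathcal Y$.** Consider the series $\det(1-t\Psi)\,m_1$. Its coefficients are sections of $M\otimes_{\mathbb T}\mathcal O_{\mathcal Y}$.

Take a complex point of $\mathcal Y$ above a good point. By (a) and (b), $\beta$ embeds $\ker\partial$ in $E_0$ and intertwines $\Phi_0$ with $\Psi$. So $\det(1-t\Phi_0\mid\ker\partial)$ divides $\det(1-t\Psi)$. By Lemma 6.1, the series is a Laurent polynomial at this point. Its degree is at most $d_0+e$, where $d_0$ is the degree of the Laurent polynomial $Dm_1$.

Since $\mathcal Y$ is smooth over $\mathbb T\otimes B$, these points are dense in its complex fibre, which is reduced. For the same reason $M\otimes_{\mathbb T}\mathcal O_{\mathcal Y}$ has no $\ell$-torsion. So all coefficients of degree greater than $d_0+e$ vanish identically on $\mathcal Y$.

**The point defined by $\sigm a$.** Let $C(\sigma)$ be the specialisation of $C$ to $A$. The inertia cohomology of $\mathcal F$ vanishes at $S$. The localisation triangle therefore gives a distinguished triangle
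$$C(\sigma)\to E\to E^*\to C(\sigma)[1],$$
compatible with Frobenius, in which $E$ and $E^*$ are placed in degree $0$.

The terms of $C(\sigma)$ are free, so the first arrow is represented by a map $\beta:C^0(\sigma)\to E$. Its compatibility with Frobenius provides a homotopy $\vartheta$ satisfying (b) with $\Psi=\Phi$. The cone of $\beta$ is quasi-isomorphic to the free module $E^*$ in degree $0$. So $(\partial,\beta)$ is a split injection, and (a) holds.

After choosing a basis of $E$, we have an $A$-valued point of $\mathcal Y$. At this point $\det(1-t\Psi)\,m_1$ specialises to $L_1(\sigma)\,m_1(\sigma)$. ∎

## 7. Proof of Theorem A

### 7.1. Proof of Proposition 3.1

Specialise (6.2) to $\sigma$ and apply Lemma 5.2. We omit $\sigma$ from the notation and put $c_2=c_0c_1$. In $(M\otimes R')[t^{\pm1}]$ we obtain
$$c_2\,D'm_2=\mu\,\delta\,t^e\,Dm_1 .$$
Multiply by the Laurent polynomial $L_2$ and use (5.1):
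$$c_2\,L_2\,(D'm_2)=D'\,(L_1m_1).$$

By Proposition 6.3, $L_1m_1$ is a Laurent polynomial. We may therefore read this identity in $(M\otimes R')((t^{-1}))$. There $D'$ acts invertibly, because its leading coefficient is a unit. Hence $c_2L_2m_2=L_1m_1$, and Lemma 4.2 gives
$$p_1=c_2\,p_2 .$$

This holds for every local factor of the Hecke algebra, with the same unit $c_2$, and $c_2$ does not depend on $g$. Proposition 3.1 now follows from (4.1). ∎

### 7.2. Invariance

**Lemma 7.1.** *The elements of $P_1(F)$ and $P_2(F)$ congruent to $1$ modulo $\mathfrak n_0$ generate a group $\Gamma$ that contains every element of $G(F)$ congruent to $1$ modulo $2\mathfrak n_0$.*

*Proof.* This is a variant of an argument in [CPS]. Let $\mathfrak a$ be the ideal defined by $\mathfrak n_0$ in the semilocal ring of $F$ at $S$. It is principal and contained in the Jacobson radical.

By block Gauss decomposition, a matrix congruent to $1$ modulo $\mathfrak a^2$ is a product of elements of $\Gamma$ and of a matrix $\mathrm{diag}(1_r,w)$ with $w\in1+\mathfrak a^2$. Write $w=1+xy$ with $x,y\in\mathfrak a$. In the last two rows and columns,
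$$\begin{pmatrix}1&0\\y&1\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix}=\begin{pmatrix}1&x/w\\0&1\end{pmatrix}\begin{pmatrix}w^{-1}&0\\0&w\end{pmatrix}\begin{pmatrix}1&0\\y/w&1\end{pmatrix}.$$
So the diagonal factor lies in $\Gamma$. Since $\mathrm{diag}(1_{r-1},w,1)\in\Gamma$, we also have $\mathrm{diag}(1_r,w)\in\Gamma$. ∎

Put $\mathfrak n=2\mathfrak n_0$, and let $K_S$ be the component of $K_{\mathfrak n}$ at $S$. By (3.1), Proposition 3.1 and Lemma 7.1, the function $\Theta_1$ is left invariant under $G(F)\cap K_S$.

Weak approximation gives $G(\mathbb A)=G(F)\,\bigl(K_S\times G(\mathbb A^S)\bigr)$. We may therefore define
$$\varphi\bigl(\gamma\,(y,g)\bigr)=\Theta_1(g)\qquad(\gamma\in G(F),\ y\in K_S,\ g\in G(\mathbb A^S)).$$
This is a function on $G(F)\backslash G(\mathbb A)/K_{\mathfrak n}$. It is an eigenfunction for $\lambda_\sigma$, because $\Theta_1$ is a sum of left translates of $W$.

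It remains to show that $\varphi$ takes an invertible value. For $y\in P_1(F_S)$ put
$$\widetilde\Theta(y,g)=\sum_{\gamma\in N(F)\backslash P_1(F)}f_1(\gamma y)\,W(\gamma g).$$
By weak approximation for $P_1$, every value of $\widetilde\Theta$ is a value of $\Theta_1$. The Whittaker coefficient of $\widetilde\Theta$ is $f_1(y)W(g)$, by the usual Fourier expansion along $P_1$. That computation involves only integrals over pro-$p$ groups, so it is valid over $R$.

This coefficient takes the value $1$. So the values of $\varphi$ generate the unit ideal of the local ring $R$, and one of them is invertible. Undoing the twist of 3.1 enlarges $\mathfrak n$ by an amount depending only on the $b_s$. This proves Theorem A. ∎

# Part IV. Deformation rings

## 8. The Hecke algebra of GL(n)

An element of $\mathcal H$ that acts as zero on $\mathcal O$-valued functions also acts as zero on $R$-valued functions. Since $\varphi$ takes an invertible value, Theorem A gives:

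(8.1) For $R$, $\sigma$ and $\mathfrak n$ as in Theorem A, $\lambda_\sigma$ factors through $\mathbb T_{\mathfrak n}$.

Consider the cuspidal data $(\tau_1,\dots,\tau_j)$ of Levi subgroups of $G$ whose induced representation has a non-zero $K_{\mathfrak n}$-fixed vector. Up to twisting by characters of the degree there are finitely many of them ([LL], Theorem 7.1.1). We choose representatives with central characters of finite order.

Let $\mathcal O'$ be a finite extension of $\mathcal O$ over which all the $\rho_{\tau_i}$ are defined. To each datum we attach the family
$$\bigoplus_{i=1}^j\rho_{\tau_i}\otimes z_i^{\deg}\qquad\text{over}\qquad\mathcal O'[z_1^{\pm1},\dots,z_j^{\pm1}].\tag{8.2}$$
Let $\widetilde{\mathbb T}$ be the product of these rings. The Frobenius eigenvalues of the families define a homomorphism $\mathcal H\to\widetilde{\mathbb T}$.

**Proposition 8.1.** *This homomorphism induces an injection $\mathbb T_{\mathfrak n}\subset\widetilde{\mathbb T}$, and $\widetilde{\mathbb T}$ is finite over $\mathbb T_{\mathfrak n}$. The algebra $\mathbb T_{\mathfrak n}$ is finitely generated, reduced and flat over $\mathcal O$.*

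*Proof.* Suppose that $h\in\mathcal H$ kills all functions. Then it kills the Eisenstein series attached to each datum, and these are non-zero for general $z_i$. So $h$ vanishes in $\widetilde{\mathbb T}$.

Conversely, suppose that $h$ vanishes in $\widetilde{\mathbb T}$. Then it kills all pseudo-Eisenstein series of level $\mathfrak n$ attached to cuspidal data. These span a dense subspace of the $K_{\mathfrak n}$-fixed vectors in $L^2$ ([MW], II.1). So $h$ acts as zero.

Fix $v\in U$. Up to a unit of $\mathcal O'$, each $z_i^{\pm\deg v}$ is an eigenvalue of $\mathrm{Fr}_v^{\pm1}$. Hence $\widetilde{\mathbb T}$ is finite over the spherical Hecke algebra at $v$, which is finitely generated over $\mathcal O$. The remaining assertions follow. ∎

## 9. Proofs of Theorems B and C

### 9.1. Proof of Theorem B

Choose $\mathfrak n$ as in Theorem A, with $b$ bounding the slopes of $\bar\sigma$, or take any larger divisor supported on $S$. Let $\widehat{\mathbb T}$ be the completion of $\mathbb T_{\mathfrak n}$ at $\mathfrak m$.

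Apply (8.1) to the finite quotients of $R^\square$. We obtain a continuous homomorphism $\widehat{\mathbb T}\to R^\square$. Its image is compact and is topologically generated by the coefficients of the characteristic polynomials of the Frobenius elements. By Chebotarev's theorem, this image is $R^{\rm tr}$.

By Proposition 8.1 and excellence, $\widehat{\mathbb T}$ is reduced and flat over $\mathcal O$. The ring $\widehat{\mathbb T}[1/\ell]$ is Jacobson, and its residue fields are finite over $\mathbb Q_\ell$. So it is enough to show that every $\mathcal O$-homomorphism $\lambda:\widehat{\mathbb T}\to\overline{\mathbb Z}_\ell$ factors through $R^\square$.

The restriction of $\lambda$ to $\mathbb T_{\mathfrak n}$ extends to $\widetilde{\mathbb T}$. It therefore comes from a member of one of the families (8.2) in which all $z_i$ are $\ell$-adic units. This member is a continuous representation of $\pi_1(U)$. By the theorems of Chebotarev and Brauer–Nesbitt, the semisimplification of its reduction is $\bar\sigma$.

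After a finite extension of the coefficients, it has a stable lattice with semisimple reduction. To find one, put the reduction in block triangular form and conjugate by a block scalar matrix whose entries are suitable fractional powers of a uniformiser. This lattice is a deformation of $\bar\sigma$, and gives the required factorisation. ∎

### 9.2. Proof of Theorem C

By [dJ], §2, it is enough to treat smooth curves. Removing a point, we may take $Y=U$. Enlarging $k$, we may assume that it is an $\mathcal O$-algebra. The representation $\sigma$ stabilises a lattice, so we regard it as taking values in $\mathrm{GL}_n(k[[T]])$.

The reductions of $\sigma$ modulo the powers of $T$ all have the same slopes. By (8.1), $\lambda_\sigma$ factors through a single algebra $\mathbb T_{\mathfrak n}$. By Proposition 8.1 it extends to $\widetilde{\mathbb T}$, with values in the valuation ring of a finite extension of $k((T))$.

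Hence $\sigma$ has the same semisimplification as some $\bigoplus_i\bar\rho_{\tau_i}\otimes z_i^{\deg}$, where the $\bar\rho_{\tau_i}$ have finite image. It follows that an open subgroup $\Pi$ of $\pi_1(\overline U)$ acts by unipotent matrices.

The group $\sigma(\Pi)$ is then a nilpotent pro-$\ell$ group of finite exponent. It is topologically finitely generated, because $\Pi$ is the fundamental group of a curve over $\overline{\mathbb F}_q$ and $\ell\neq p$. It is therefore finite. ∎

### 9.3. Representations modulo ℓ

**Corollary 9.1.** *For every $\ell\neq p$ and every $n$, the following hold.*

(i) *The map $\bar\sigma\mapsto\lambda_{\bar\sigma}$ is a bijection from the isomorphism classes of continuous semisimple representations $\pi_1(U)\to\mathrm{GL}_n(\overline{\mathbb F}_\ell)$ onto the homomorphisms $\mathcal H\to\overline{\mathbb F}_\ell$ that factor through some $\mathbb T_{\mathfrak n}$.*

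(ii) *Every such $\bar\sigma$ is the semisimplified reduction of an $\ell$-adic representation of $\pi_1(U)$.*

(iii) *Up to twisting by characters of the degree, only finitely many irreducible $\bar\sigma$ have slopes at most $b$.*

*Proof.* By (8.1), each $\lambda_{\bar\sigma}$ factors through $\mathbb T_{\mathfrak n}$, for a divisor $\mathfrak n$ that depends only on a bound for the slopes. By Proposition 8.1, every $\overline{\mathbb F}_\ell$-point of $\mathbb T_{\mathfrak n}$ comes from one of the finitely many families (8.2), with $z_i\in\overline{\mathbb F}_\ell^\times$. Together with the theorems of Chebotarev and Brauer–Nesbitt, this gives (i).

Lifting the $z_i$ gives (ii). If $\bar\sigma$ is irreducible then $j=1$, which gives (iii). ∎
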